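\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\bw}{{\textstyle\bigwedge}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }

\begin{document}

\title[Twistor spaces and the $\ddb$-lemma]{Twistor spaces with two
parameters, the $\ddb$-lemma and the Fr\"olicher spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use twistor spaces with an enlarged space of parameters to answer
questions on the cohomology of compact complex manifolds. The twistor
space of a Hopf surface fibres over a product of two spheres. By
exchanging the spheres we obtain a simply connected $\ddb$-threefold
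that contains a Hopf surface. Hence the $\ddb$-lemma does not pass to
submanifolds, and it is not a bimeromorphic invariant in any dimension
$n\geq4$. Degeneration of the Fr\"olicher spectral sequence at $E_1$ is
likewise not a bimeromorphic invariant for $n\geq5$. These dimensions
are optimal. In the last part we construct, for every $n\geq3$, a
complex structure on $\Sp^3\times T^{2n-3}$ with $d_{n-1}\neq0$. No
later differential can be non-zero in dimension $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The $\ddb$-lemma was isolated by Deligne, Griffiths, Morgan and
Sullivan \cite{DGMS} as the property behind the Hodge decomposition of
a compact K\"ahler manifold. They showed that it descends along
modifications. Whether it also ascends, and is thus a bimeromorphic
invariant, was asked by Alessandrini \cite{Al}. The answer is positive
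for threefolds \cite{RYY,YY}. In general the question amounts to asking
whether submanifolds inherit the lemma \cite{ASTT,Me2,St2}. To the best
of our knowledge, both forms of the question have remained open.

The Fr\"olicher spectral sequence measures the distance between
Dolbeault and de Rham cohomology. Griffiths and Harris \cite{GH} raised
the question of how late it can degenerate. A non-zero differential
$d_r$ requires dimension at least $r+1$. This bound is attained for
$r=2$ \cite{CFGU}, whereas the examples of Bigalke and Rollenske
\cite{BR}, which exist for all $r$, have dimension $4r-2$. The problem
of reaching page $n-1$ in dimension $n$ is posed by Stelzig in
\cite{St3}.

Our first construction echoes an idea of Deschamps \cite{De}. He replaced the
twistor sphere of a four-manifold by the space $\Sp^2\times\Sp^2$ of
\emph{pairs} of complex structures. For a Hopf surface the twistor
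space itself fibres over this product, so it has a symmetry exchanging
the two members of a pair. We shall see that the Dolbeault classes
which violate the $\ddb$-lemma are odd under this symmetry. They
disappear in the quotient, but the Hopf surface survives there as a
submanifold. This gives a negative answer to both forms of the first
question, in the smallest possible dimensions (cf.\ Theorem 1). A
similar quotient settles the corresponding question for degeneration at
$E_1$ (cf.\ Theorem 2).

In the last part we work in arbitrary dimension and enlarge the twistor
sphere further, to the space of all linear complex structures. A
sufficiently general rational curve in that space produces an $n$-fold
with $d_{n-1}\neq0$ (cf.\ Theorem 3). So the bound $r+1$ is attained
for every $r\geq2$.

\section{Preliminaries}

Complex manifolds are compact and connected unless they appear as
covering spaces or as local pieces. Their dimensions are complex
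dimensions.

\subsection{The Fr\"olicher spectral sequence}
Let $X$ be an $n$-fold and $A^k$ its space of complex $k$-forms. The
filtration $F^pA^k=\bigoplus_{j\geq p}A^{j,k-j}$ defines a spectral
sequence with $E_1^{p,q}=H^{p,q}_{\db}(X)$, which converges to
$H^*(X,\C)$. We need its description on the first column. A $q$-form
$\alpha$ with $d\alpha\in F^r$ defines a class
$[\alpha]\in E_r^{0,q}$, and
\begin{equation}\label{dr}
d_r[\alpha]=0\iff d(\alpha-\alpha')\in F^{r+1}
\ \text{ for some }\alpha'\in F^1A^q.
\end{equation}

\head{Property \cite{St2}.} On an $n$-fold, $d_r=0$ for all $r\geq n$.

\medskip
Indeed, for reasons of degree only $d_n:E_n^{0,n-1}\to E_n^{n,0}$ and
its Serre dual have to be considered. An exact $(n,0)$-form $\gamma$
satisfies $\int\gamma\wedge\bar\gamma=0$, so it vanishes.

\subsection{The $\ddb$-lemma}

\head{Definition \cite{DGMS}.} We call $X$ a \emph{$\ddb$-manifold} if
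every form that is $\partial$-closed, $\db$-closed and $d$-exact is
$\ddb$-exact.

\head{Property \cite[5.21]{DGMS}.} This holds if and only if the
Fr\"olicher spectral sequence degenerates at $E_1$ and
$H^k(X,\C)=\bigoplus_{p+q=k}F^pH^k\cap\overline{F^qH^k}$ for all $k$.
In particular the odd Betti numbers of a $\ddb$-manifold are even.

\medskip
We say that a class in $H^{p,q}_{\db}(X)$ is \emph{closed} if it is
represented by a $d$-closed $(p,q)$-form, that is, if it comes from
Bott--Chern cohomology. On a K\"ahler manifold every class is closed.
Closed classes are stable under sums, products and holomorphic
pull-backs. They are also stable under holomorphic push-forwards,
because Bott--Chern and Dolbeault cohomology can both be computed with
currents. The next criterion is standard, and we recall its proof.

\head{Proposition 1.} If every Dolbeault class of $X$ is closed, then
$X$ is a $\ddb$-manifold.

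\head{Proof.} All the differentials $d_r$ vanish. Let
$\mathcal H^{p,q}\subset H^{p+q}(X,\C)$ consist of the classes of
$d$-closed $(p,q)$-forms. It maps onto $E_\infty^{p,q}=E_1^{p,q}$, so
$F^pH^k=\sum_{j\geq p}\mathcal H^{j,k-j}$.

This sum is direct. Suppose that $\sum x_j=0$ with
$x_j\in\mathcal H^{j,k-j}$. Then $x_j$ pairs to zero with
$\mathcal H^{n-i,n-k+i}$: for $i\neq j$ by type, and for $i=j$ by the
relation. These spaces span $H^{2n-k}$, so $x_j=0$. Since
$\overline{\mathcal H^{p,q}}=\mathcal H^{q,p}$, the property above
applies. $\square$

\head{Corollary 1.} Let a finite group $G$ act faithfully and
holomorphically on $X$, with smooth quotient. If every $G$-invariant
Dolbeault class of $X$ is closed, then $X/G$ and the products
$(X/G)\times\PP^k$ are $\ddb$-manifolds.

\head{Proof.} Let $f:X\to X/G$ be the projection and $\xi$ a Dolbeault
class of $X/G$. The class $f^*\xi$ is invariant, hence closed, so
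$|G|\,\xi=f_*f^*\xi$ is closed. For the products, use the K\"unneth
formula. $\square$

\subsection{Blow-ups}

\head{Theorem \cite{RYY,St1,Me1}.} Let $\sigma:\widetilde X\to X$ be
the blow-up along a submanifold $C$ of codimension $k\geq2$, and let
$j:D\to\widetilde X$ be the exceptional divisor. Then
\begin{equation}\label{span}
H_{\db}(\widetilde X)=\sigma^*H_{\db}(X)+j_*H_{\db}(D),
\end{equation}
\begin{equation}\label{num}
h^{p,q}(\widetilde X)=h^{p,q}(X)+\sum_{i=1}^{k-1}h^{p-i,q-i}(C),\qquad
b_l(\widetilde X)=b_l(X)+\sum_{i=1}^{k-1}b_{l-2i}(C).
\end{equation}

\head{Theorem \cite{RYY,YY,St1}.} The $\ddb$-lemma is a bimeromorphic
invariant in dimension at most three. Degeneration at $E_1$ is a
bimeromorphic invariant in dimension at most four.

\subsection{Twistor spaces}
The twistor space of an oriented Riemannian four-manifold $M$ is the
$\Sp^2$-bundle of positive orthogonal complex structures \cite{AHS}.

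\head{Definition \cite{De}.} The generalized twistor space of $M$ is
the bundle of generalized almost complex structures compatible with the
metric. Its points are pairs $(u_1,u_2)$ of orthogonal complex
structures on a tangent space. The component $\mathcal Z^{++}(M)$ on
which both are positive has fibre $\Sp^2\times\Sp^2$, and its diagonal
is the ordinary twistor space.

\head{Example.} Identify $\C^2$ with the quaternions $\mathbb H$. The
twistor space of $\Sp^4=\mathbb H\cup\{\infty\}$ is $\PP^3$, with
projection $[x:y]\mapsto xy^{-1}$. The lines $x=0$ and $y=0$ are the
fibres over $0$ and $\infty$.

\section{A twistor space over a pair of spheres}

\subsection{Construction}
Put
\[
\Omega=\big\{[x:y]\in\PP^3\ :\ x,y\in\C^2\setminus\{0\}\big\},\qquad
g[x:y]=[2x:y],\qquad Z=\Omega/\langle g\rangle .
\]
This is the twistor space of the Hopf surface $M=\mathbb H^*/2^{\Z}$
(see \cite{Po}). The map
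\[
\pi:Z\longrightarrow\PP^1\times\PP^1,\qquad [x:y]\longmapsto([x],[y]),
\]
is a holomorphic principal bundle under the elliptic curve
$\C^*/2^{\Z}$. Fix $p\in\PP^1$ and set
\[
\Sigma=\pi^{-1}\big(\PP^1\times\{p\}\big)\simeq
(\C^2\setminus\{0\})/2^{\Z}.
\]
It is a Hopf surface, and $b_1(\Sigma)=1$.

The involution $\iota[x:y]=[y:x]$ satisfies $\iota g\iota=g^{-1}$. It
therefore descends to $Z$, where it covers the exchange of the two
factors of $\PP^1\times\PP^1$.

\head{Remark.} The preimage under $\pi$ of a line in either ruling is a
section of $Z\to M$, hence a complex structure on $M$. So $M$ carries
two spheres of complex structures. Choosing one structure from each
gives a section of $\mathcal Z^{++}(M)$, and this identifies the base
of $\pi$ with the fibre of $\mathcal Z^{++}(M)$. The involution $\iota$
lifts the inversion of $\mathbb H^*$, which exchanges the two spheres.
This picture illustrates the construction, but the proofs use only the
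explicit formulas above.

\subsection{Comparison with earlier quotient constructions}
Fine and Panov \cite{FP} divide a twistor space by an involution and
resolve the quotient, in order to remove the fundamental group.
Angella, Suwa, Tardini and Tomassini \cite{ASTT} use a finite quotient
to remove unwanted cohomology classes, and so obtain a $\ddb$-manifold
from the Iwasawa manifold. We borrow both devices. Our additional
requirement is that the quotient map be an embedding on a submanifold
that violates the $\ddb$-lemma. With two rulings available, one blow-up
along a curve achieves this.

\subsection{The threefold $W$}
The surfaces $\Sigma$ and $\iota\Sigma=\pi^{-1}(\{p\}\times\PP^1)$ meet
transversally along the $\iota$-invariant elliptic curve
$C=\pi^{-1}(p,p)$. Let $Z_1$ be the blow-up of $Z$ along $C$. The
involution lifts to $Z_1$, and its fixed locus is a disjoint union of
smooth submanifolds. Let $Z_2$ be the blow-up of $Z_1$ along the
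components of this locus that have dimension zero or one.

The involution lifts again. Near a fixed point of $Z_1$ it is linear in
suitable coordinates, and it acts by $-1$ in the directions normal to
the fixed locus. Hence on $Z_2$ it fixes the new exceptional divisors
pointwise, and it is a reflection near each of its fixed points. The
quotient
\[
W=Z_2/\langle\iota\rangle
\]
is therefore a smooth threefold. We can now state our first result.

\head{Theorem 1.}
\begin{enumerate}
\item[a)] The threefold $W$ is a simply connected $\ddb$-manifold, and
it contains the Hopf surface $\Sigma$ as a smooth hypersurface.
\item[b)] For every $n\geq4$, the $n$-fold $W\times\PP^{n-3}$ is a
simply connected $\ddb$-manifold, and its blow-up along
$\Sigma\times\{\mathrm{pt}\}$ is not a $\ddb$-manifold.
\end{enumerate}

\medskip
The dimension in a) is optimal because curves are K\"ahler. The
dimension in b) is optimal by the second theorem of Section 2.3.

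\section{Proof}

\subsection{Technical lemma}
We first compute the part of the Dolbeault cohomology of $Z$ that is
fixed by $\iota$.

\head{Technical lemma A.} Every $\iota$-invariant Dolbeault class of
$Z$ is closed.

\medskip
Consider the forms
\[
\varphi=\partial\log\frac{|x|^2}{|y|^2},\qquad
\omega_1=\db\partial\log|x|^2,\qquad
\omega_2=\db\partial\log|y|^2 .
\]
They are invariant under $g$, so they are defined on $Z$. The
$\omega_i$ are purely imaginary and are pulled back from the two
factors $\PP^1$, so $\omega_i^2=0$. Put $\delta=\omega_1-\omega_2$,
$s=\omega_1+\omega_2$ and $v=\omega_1\omega_2$. Then
\begin{equation}\label{rel}
d\varphi=\db\varphi=\delta,\qquad
d\bar\varphi=\partial\bar\varphi=-\delta,\qquad
\delta s=\delta v=0,\qquad \delta^2=-2v .
\end{equation}
Let $\mathcal M$ be the algebra generated by
$\varphi,\bar\varphi,\omega_1,\omega_2$. It has dimension sixteen and
is stable under $\partial$, $\db$ and $\iota$. The following is a case
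of the usual model of a principal torus bundle \cite{Ta}.

\head{Proposition 2.} The inclusion of $\mathcal M$ in the forms of $Z$
is an isomorphism in $\db$-cohomology.

\head{Proof.} Filter both complexes by the degree along the base of
$\pi$. For $Z$ this gives Borel's spectral sequence \cite{Bo}.
Translations act trivially on the Dolbeault cohomology of the fibre, so
the second page is
$H_{\db}(\PP^1\times\PP^1)\otimes H_{\db}(\C^*/2^\Z)$. For $\mathcal M$
the second page is $\mathcal M$ itself.

The forms $1,\omega_1,\omega_2,v$ give a basis of the first factor. The
form $\varphi$ restricts to $dt/t$ on the fibre $t\mapsto[tx:y]$, so
$1,\varphi,\bar\varphi,\varphi\bar\varphi$ give a basis of the second.
The inclusion is thus an isomorphism on the second page, hence in
cohomology. $\square$

\head{Proof of technical lemma A.} The involution changes the sign of
$\varphi$, $\bar\varphi$ and $\delta$, and it fixes $s$ and $v$. The
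invariant subcomplex of $\mathcal M$ therefore has the basis
\[
1,\quad s,\quad \varphi\bar\varphi\,s,\quad \varphi\bar\varphi\,v,
\qquad\qquad
\varphi\bar\varphi,\quad \bar\varphi\,\delta,\quad
\varphi\,\delta,\quad v .
\]
By \eqref{rel} the first four forms are $d$-closed. The last four span
a $\db$-acyclic subcomplex, because
\[
\db(\varphi\bar\varphi)=\bar\varphi\,\delta,\qquad
\db(\varphi\,\delta)=-2v .
\]
Taking invariants under a finite group is exact. By Proposition 2, the
invariant Dolbeault cohomology of $Z$ is spanned by the first four
forms. $\square$

\head{Corollary 2.} Every $\iota$-invariant Dolbeault class of $Z_2$ is
closed.

\head{Proof.} Let $\sigma$ be one of the two blow-ups $Z_1\to Z$ and
$Z_2\to Z_1$, and assume the assertion for its target. Each component
of the exceptional divisor $D$ is a projective plane or a ruled
surface, so all its Dolbeault classes are closed. By \eqref{span},
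applied to one component of the centre at a time, an invariant class
$\xi$ can be written $\sigma^*\eta+j_*\zeta$. Averaging gives
\[
2\xi=\sigma^*(\eta+\iota^*\eta)+j_*\zeta+\iota^*j_*\zeta .
\]
The class $\eta+\iota^*\eta$ is invariant, hence closed, and the last
two terms are closed as well. $\square$

\subsection{Proof of Theorem 1}

\par\medskip\noindent\underline{\textsc{The $\ddb$-lemma}}\par\medskip

Corollaries 1 and 2 show that $W$ and $W\times\PP^{n-3}$ are
$\ddb$-manifolds.

\par\medskip\noindent\underline{\textsc{The Hopf surface}}\par\medskip

The curve $C$ is a smooth divisor in $\Sigma$, so the proper transform
$\Sigma_1\subset Z_1$ is isomorphic to $\Sigma$. Since $\Sigma$ and
$\iota\Sigma$ meet transversally along $C$ and nowhere else, we have
$\Sigma_1\cap\iota\Sigma_1=\emptyset$. In particular $\Sigma_1$ avoids
the fixed locus of $\iota$, and the second blow-up leaves it unchanged.
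The quotient map is injective on $\Sigma_1$ and is a local
biholomorphism near it. So $\Sigma$ embeds in $W$.

\par\medskip\noindent\underline{\textsc{The fundamental group}}\par\medskip

The domain $\Omega$ is the complement of two lines in $\PP^3$, so it is
simply connected. Let $\Omega_i\to Z_i$ be the coverings induced by
$\Omega\to Z$. They are obtained from $\Omega$ by blowing up, so they
are simply connected too.

We have $W=\Omega_2/\Gamma$, where the group $\Gamma$ is generated by
the involutions $\iota$ and $g\iota$ and acts properly discontinuously.
In $\Omega$ these involutions fix the lines $x=y$ and $x=\sqrt2\,y$
pointwise. Neither line lies over $C$, so both involutions have fixed
points in $\Omega_1$, and then in $\Omega_2$. By Armstrong's theorem
\cite{Ar}, $\pi_1(W)$ is the quotient of $\Gamma$ by the subgroup
generated by the elements that have fixed points. It is trivial. This
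proves a).

\par\medskip\noindent\underline{\textsc{The blow-up}}\par\medskip

Let $Y=W\times\PP^{n-3}$. The surface $\Sigma\times\{\mathrm{pt}\}$ has
codimension $n-2\geq2$ in $Y$. By \eqref{num} the blow-up along it
satisfies
\[
b_3(\widetilde Y)=b_3(Y)+b_1(\Sigma)=b_3(Y)+1 .
\]
As $Y$ is a $\ddb$-manifold, $b_3(Y)$ is even. So $b_3(\widetilde Y)$
is odd, and $\widetilde Y$ is not a $\ddb$-manifold. This proves b).
$\square$

\section{Degeneration at the first page}

The Fr\"olicher spectral sequence of a surface always degenerates at
$E_1$, so the blow-ups of Theorem 1 preserve this weaker property. Its
bimeromorphic invariance is left open in \cite{RYY} from dimension five
on. To destroy it we need a centre of dimension three.

\head{Theorem 2.} For every $n\geq5$ there is an $n$-dimensional
$\ddb$-manifold with a blow-up along a submanifold whose Fr\"olicher
spectral sequence does not degenerate at $E_1$.

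\head{Proof.} Let $\epsilon=e^{2\pi i/3}$, and let $I$ be the quotient
of the complex Heisenberg group by its lattice of matrices with entries
in $\Z[\epsilon]$. It has a holomorphic coframe
$\varphi_1,\varphi_2,\varphi_3$ with $d\varphi_1=d\varphi_2=0$ and
$d\varphi_3=-\varphi_1\varphi_2$. By \cite{Sa},
\[
H_{\db}(I)=\bw(\varphi_1,\varphi_2,\varphi_3)\otimes
\big\langle 1,\ \bar\varphi_1,\ \bar\varphi_2,\
\bar\varphi_1\bar\varphi_3,\ \bar\varphi_2\bar\varphi_3,\
\bar\varphi_1\bar\varphi_2\bar\varphi_3\big\rangle .
\]
This space has dimension $48$, while the Betti numbers of $I$ add up to
$36$.

As in \cite{ASTT}, let $\Z/3$ act on $I$ so that its generator
multiplies $\varphi_1,\varphi_2,\varphi_3$ by
$\epsilon,\epsilon,\epsilon^2$. The six forms in the second factor are
$d$-closed and have eigenvalue $1$ or $\epsilon^{-1}$. An invariant
class therefore involves only holomorphic monomials of eigenvalue $1$
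or $\epsilon$. The only holomorphic monomial that is not $d$-closed is
$\varphi_3$, whose eigenvalue is $\epsilon^2$. So all invariant classes
are closed.

Let $\Z/3$ act on an elliptic curve $\mathcal E$ by a translation of
order three. This action is trivial on $H_{\db}(\mathcal E)$, and the
diagonal action on $I\times\mathcal E$ is free. By Corollary 1,
\[
Y=\big((I\times\mathcal E)/(\Z/3)\big)\times\PP^{n-4}
\]
is a $\ddb$-manifold. It contains a copy of $I$ in codimension
$n-3\geq2$. By \eqref{num} the blow-up along this copy satisfies
\[
\sum h^{p,q}(\widetilde Y)-\sum b_l(\widetilde Y)=(n-4)(48-36)>0.
\quad\square
\]

\section{Arbitrary dimension}

We now turn to the late pages of the spectral sequence. Fix $n\geq3$
and put $m=n-1$. Let $T=\R^{2m}/\Z^{2m}$, and let
$U=(\R^{2m})^*\otimes\C$ be its space of constant one-forms. A linear
complex structure on $\R^{2m}$ is determined by its space $P\subset U$
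of $(1,0)$-forms. All such structures form the open set
\[
\mathcal C=\{P\in \mathrm{Gr}(m,U)\ :\ P\oplus\bar P=U\}.
\]
The twistor fibre of orthogonal structures is a compact submanifold of
$\mathcal C$, much as the generalized twistor fibre of \cite{De} lies
in the non-compact space of all generalized complex structures.

Let $z\mapsto P_z$ be a holomorphic map $\PP^1\to\mathcal C$, and let
$\mathcal P\subset U\otimes\OO$ be the corresponding bundle. Every
vector of $\C^{2m}$ defines a holomorphic section of $\mathcal P^*$,
and the real vectors map isomorphically onto each fibre. So
$\mathcal P^*/\Z^{2m}$ is a holomorphic family of complex tori over
$\PP^1$. Such families go back to Blanchard \cite{Bl}; see also
\cite{So,Ca}.

\head{Definition.} Let $c\in\Z^{2m}$ be primitive. Restrict this family
to $\PP^1\setminus\{\infty\}$ and to $\PP^1\setminus\{0\}$, and glue
the two pieces over $\C^*$ by translation by the holomorphic section
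$\frac{\log z}{2\pi i}\,c$. This section is well defined modulo
$\Z^{2m}$. We denote the resulting $n$-fold by $f:X\to\PP^1$.

\medskip
Over the unit circle the gluing is translation by
$\frac{\arg z}{2\pi}c$. So $X$ is a smooth principal $T$-bundle with
Chern class $\pm c$. It is the product of the Hopf fibration
$\Sp^3\to\Sp^2$ with $T^{2m-1}=T/\R c$.

\head{Theorem 3.} For every $n\geq3$ the curve $(P_z)$ can be chosen so
that, on the $n$-fold $X\simeq\Sp^3\times T^{2n-3}$, the differential
\[
d_{n-1}:E_{n-1}^{0,n-1}\longrightarrow E_{n-1}^{n-1,1}
\]
has rank at least $\binom{2n-3}{n-2}$. Consequently, for every
$r\geq2$, the smallest dimension of a compact complex manifold with
$d_r\neq0$ is $r+1$.

\medskip
The curve is provided by the following lemma.

\head{Technical lemma B.} For every $m\geq2$ there is a holomorphic map
$z\mapsto P_z$ from $\PP^1$ to $\mathcal C$ such that the lines
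$\bw^mP_z$ span $\bw^mU$.

\head{Proof.} Give $U$ the complex bilinear extension of the Euclidean
form. Every isotropic $m$-plane $P$ belongs to $\mathcal C$, since an
element of $P\cap\bar P$ is orthogonal to its own conjugate. Write
$U=L\oplus L^*$ with $L$ and $L^*$ isotropic. The graph of a skew map
$L\to L^*$ is isotropic.

Choose a polynomial family $A(z)$ of skew maps with $A(0)=0$, whose
values span the space of all skew maps. The graphs extend to a
holomorphic map from $\PP^1$ to the isotropic Grassmannian, hence to
$\mathcal C$. As $m\geq2$, the maps $A(z)$ have no common kernel, so
their graphs have no common non-zero vector. The corresponding bundle
$\mathcal P\subset U\otimes\OO$ thus has no non-zero section. It splits
as $\bigoplus\OO(-e_j)$ with all $e_j\geq1$. Put $N=\binom{2m}{m}$.
After composing with $z\mapsto z^N$ we may assume that all $e_j\geq N$.

Now vary the inclusion of $\mathcal P$ within the vector space
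\[
\mathcal U=\mathrm{Hom}(\mathcal P,U\otimes\OO)
=\bigoplus_j U\otimes H^0(\OO(e_j)).
\]
The maps that are injective on every fibre, with image in $\mathcal C$,
form a non-empty open subset $\mathcal U_0$, because $\PP^1$ is
compact. Fix distinct points $z_1,\dots,z_N$. For $u\in\mathcal U$, let
$\Delta(u)$ be the determinant of the $N$ vectors of $\bw^mU$ obtained
by applying $\bw^mu$ to fixed generators of the lines
$\bw^m\mathcal P_{z_i}$. Since $e_j\geq N$, the values of $u$ at the
$z_i$ can be prescribed arbitrarily, for instance so that their images
are the $N$ coordinate $m$-planes. Hence $\Delta$ is a non-zero
polynomial on $\mathcal U$. Any $u\in\mathcal U_0$ with
$\Delta(u)\neq0$ gives the required curve. $\square$

\head{Remark.} It is essential to leave the compact twistor fibre.
Along a curve of orthogonal structures, the lines $\bw^mP_z$ stay in
one eigenspace of the Hodge operator.

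\head{Proof of Theorem 3.} Take the curve of technical lemma B. Choose
a connection on the $T$-bundle $X$ with curvature $\rho\otimes c$,
where $\rho$ is a nowhere zero two-form on $\PP^1$ of integral $\pm1$.
Each $a\in\bw U$ then defines a form $\widehat a$ on $X$. It restricts
to $a$ on the fibres, and
\[
d\widehat a=f^*\rho\wedge\widehat{i_ca},
\]
where $i_c$ is contraction with $c$. We extend the notation to
$\bw U$-valued forms on the base by
$\widehat{\mu\otimes a}=f^*\mu\wedge\widehat a$. If $\lambda$ is such a
one-form, then $d\widehat\lambda=\widehat{d\lambda}$, since there are
no three-forms on $\PP^1$.

\par\medskip\noindent\underline{\textsc{Classes that reach the page $E_m$}}\par\medskip

Let $a\in\bw^mU$. Consider the integrals $\int\rho\,\psi$, where $\psi$
runs over the smooth sections of $\bw^{m-1}\mathcal P$. They form a
linear subspace of $\bw^{m-1}U$, which is closed because the dimension
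is finite. Sections concentrated near a point $z$ show that this
subspace contains $\bw^{m-1}P_z$, and hence $i_c\bw^mP_z$. By technical
lemma B it contains $i_ca$.

We can therefore choose $\psi$ with $\int\rho\,(\psi-i_ca)=0$, and
write $\rho\,(\psi-i_ca)=d\lambda$. The $m$-form
$\alpha=\widehat a+\widehat\lambda$ restricts to $a$ on every fibre,
and
\[
d\alpha=f^*\rho\wedge\widehat\psi .
\]
If $h\in P_z$, then $\widehat h$ restricts to a $(1,0)$-form on the
fibre $X_z$. At the points of that fibre, $\widehat h$ is thus of type
$(1,0)$ modulo $d\bar z$. Since $f^*\rho$ is a multiple of
$dz\wedge d\bar z$, the form $d\alpha$ has type $(m,1)$. So $\alpha$
defines a class $[\alpha]\in E_m^{0,m}$.

\par\medskip\noindent\underline{\textsc{The differential of these classes}}\par\medskip

We show that $d_m[\alpha]=0$ forces $i_ca=0$. By \eqref{dr} there is
then $\alpha'\in F^1A^m$ such that $d(\alpha-\alpha')$ has type
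$(n,0)$. An exact $(n,0)$-form vanishes, so $\alpha-\alpha'$ is closed.

Its restriction to a fibre has a class $a_0\in H^m(T,\C)=\bw^mU$, which
does not depend on the fibre. Recall that $X=\Sp^3\times T/\R c$, and
that a fibre is the product of a Hopf circle with $T/\R c$. Hence $a_0$
is pulled back from $T/\R c$, which means that $i_ca_0=0$.

On each fibre $X_z$, the form $\alpha'$ is closed and has class
$a-a_0$. It has no component of type $(0,m)$, so its wedge product with
the holomorphic volume form of $X_z$ is zero. Therefore
\[
(a-a_0)\wedge\bw^mP_z=0\qquad\text{for all }z .
\]
By technical lemma B we get $a=a_0$, and so $i_ca=0$.

Finally, choose $\alpha$ linearly in $a$, as $a$ runs over a complement
of $\ker i_c$ in $\bw^mU$. The map $a\mapsto d_m[\alpha]$ is injective
on this complement, whose dimension is
$\binom{2m-1}{m-1}=\binom{2n-3}{n-2}$. The last assertion of the
theorem follows from the property recalled in Section 2.1. $\square$

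\head{Remark.} Up to Serre duality, one other position is available for
a differential $d_{n-1}$ on an $n$-fold, namely
$E_{n-1}^{0,n-2}\to E_{n-1}^{n-1,0}$. We make no claim about it.

\end{document}
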